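\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}\def\GU{\mathrm{GU}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\Pa{\mathrm{Pa}}\def\Hs{\mathrm{K}}\def\Frob{\mathrm{Frob}}\def\tr{\mathrm{tr}}
\def\Hom{\mathrm{Hom}}\def\Spec{\mathrm{Spec}\,}\def\Ann{\mathrm{Ann}}\def\rH{\mathrm{H}}
\def\AA{\mathbb{A}}\def\FF{\mathbb{F}}\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}
\def\fm{\mathfrak{m}}\def\ram{\mathfrak{i}}\def\sA{\mathsf{A}}

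\begin{document}
\title[Level lowering in arbitrary weight]{Level lowering for Siegel paramodular forms of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ribet's level lowering theorem for Siegel modular forms of genus two in every weight, including the non-cohomological weight $2$ of abelian surfaces, and modulo every power of a prime $l\geq 7$ not dividing the level. When the residual image is large, a paramodular form is old at an odd prime $p$ dividing its level once if and only if its Galois representation is unramified at $p$. Nothing is assumed about $p$ modulo $l$, the Frobenius at $p$, the ramification at other primes, or the Galois representation at $l$. As an application we express the component groups of paramodular abelian surfaces through congruences with oldforms of weight $2$.
\end{abstract}
\maketitle
\tableofcontents

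\section{Introduction}
\subsection{Motivations}
Ribet's theorem \cite{Ri} removes a prime $p$ from the level of a mod $l$ eigenform whose Galois representation is unramified at $p$. Its use for elliptic curves depends on two features. The weight stays equal to $2$ however large $l$ is, and the theorem holds for every $p$, even when the Frobenius at $p$ is scalar. The scalar case is the one that Mazur's principle cannot reach.

For $\GSp_4$, van Hoften \cite{vH} proved a form of Mazur's principle, and Wang \cite{Wa1} adapted Ribet's method. Wang's main theorem concerns weights $k_1\geq k_2\geq 3$ with $k_1+k_2\leq l+1$. Besides large image, it assumes rigidity at the bad primes, concentration and semisimplicity of mod $l$ cohomology, and a genericity condition at $p$ which excludes scalar Frobenius.

Abelian surfaces, however, correspond to paramodular forms of weight $2$ \cite{BK,BCGP25}. These do not occur in the \'etale cohomology of Siegel threefolds. One can multiply by the Hasse invariant and then lower the level, but the weight then depends on $l$, and the uniformity in $l$ is lost. In this article we lower the level without changing the weight.

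\subsection{Main results}
Let $l\geq 7$, and let $\cO$ be the ring of integers of a finite extension $E/\QQ_l$, with uniformizer $\varpi$ and residue field $k$. Put $\Lambda=\cO/\varpi^n$. Let $\kappa=(k_1,k_2)$ be any pair of integers with $k_1\geq k_2$ and $k_1\equiv k_2 \bmod 2$. For a level $K$ prime to $l$ which contains the scalar units, let
\[\cM_\kappa(K,\Lambda)=\rH^0\bigl(X_K,\ \mathrm{Sym}^{k_1-k_2}\omega\otimes(\det\omega)^{k_2}\otimes\Lambda\bigr)\]
be the space of Siegel modular forms in the sense of Katz.

A maximal ideal $\fm$ of the unramified Hecke algebra $\TT$ is called \emph{large} if its Galois representation $\bar\rho:G_\QQ\to\GSp_4(k)$ satisfies
\[\Sp_4(k')\subset\bar\rho(G_\QQ)\subset k^\times\GSp_4(k')\]
for some subfield $k'\subset k$. We shall see that $\bar\rho$ then lifts to a representation $\rho$ over the image of $\TT$ in the endomorphisms of $\cM_\kappa(K,\Lambda)_\fm$. The \emph{ramification ideal} $\ram_p$ is generated by the entries of $\rho(\sigma)-1$, for $\sigma$ in the inertia group at $p$.

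Write $\Hs(p)=\GSp_4(\ZZ_p)$. Let $\Pa(p)$ be the paramodular group and $u$ its Atkin--Lehner element. The two degeneracy maps from level $\Hs(p)$ to level $\Pa(p)$ are
\[\theta_\eta f=(1+\eta u)\sum_{g\in \Pa(p)/(\Pa(p)\cap \Hs(p))}gf,\qquad \eta=\pm1 .\]
A form is \emph{$p$-old} if it lies in the sum of their images.

\begin{Thm}\label{A}
Let $p\neq l$ be an odd prime and let $\fm$ be large. For every weight $\kappa$, every $n$, and every level $K^{pl}$ away from $pl$ containing the scalar units, the map
\[\theta_+\oplus\theta_-:\ \cM_\kappa(K^{pl}\Hs(p),\Lambda)_\fm^{\oplus2}\longrightarrow\cM_\kappa(K^{pl}\Pa(p),\Lambda)_\fm\]
is injective, and its image is exactly the submodule killed by $\ram_p$.
\end{Thm}

So the form itself is old, and not only its system of eigenvalues. For eigenforms this gives Serre's epsilon conjecture in the following form. We write $\Pa(N)$ for the global paramodular group of level $N$.

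\begin{Thm}\label{B}
Let $l\nmid N$, and let $f\in\cM_\kappa(\Pa(N),\Lambda)$ be an eigenform with $\varpi^{n-1}f\neq0$ whose maximal ideal is large. Let $P$ be a product of distinct odd primes $p$ such that $p\,\|\,N$ and $\rho_f:G_\QQ\to\GSp_4(\Lambda)$ is unramified at $p$. Then there is an eigenform $g\in\cM_\kappa(\Pa(N/P),\Lambda)$ with $\varpi^{n-1}g\neq 0$ and $\rho_g\cong\rho_f$.
\end{Thm}

As for elliptic modular forms of weight one, $g$ is a Katz form, and we do not claim that it lifts to characteristic zero.

An abelian surface $\sA/\QQ$ of conductor $N$ is \emph{paramodular} if its good Euler factors are those of a rational cuspidal eigenform $f_\sA$ of weight $2$ and level $\Pa(N)$. We scale $f_\sA$ to be integral and primitive at $l$. For $p\,\|\,N$, let $c_p$ be the order of the geometric component group of the N\'eron model at $p$.

\begin{Thm}\label{C}
Let $\sA$ be paramodular of conductor $N$. Let $l\geq7$ be prime to $N$, and suppose that the Galois image on $\sA[l]$ is $\GSp_4(\FF_l)$.
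\begin{enumerate}
\item For odd $p\,\|\,N$, the form $f_\sA \bmod l^n$ is $p$-old if and only if $l^n\mid c_p$.
\item Let $N=MP$ with $P$ odd, squarefree and prime to $M$, and suppose that $l\mid c_p$ for all $p\mid P$. Unless $l$ lies in a finite set depending only on $M$, the eigenvalues of $f_\sA$ are congruent, modulo a prime above $l$, to those of a classical cuspidal eigenform of weight $2$ and level $\Pa(M)$ which is not a Gritsenko lift.
\item If $N$ is odd and squarefree, then $l$ does not divide all the $c_p$. In particular $l\nmid c_N$ if $N$ is an odd prime.
\end{enumerate}
\end{Thm}

Part (2) is the genus two version of the statement used in the Frey curve method. Part (3) is an analogue of the theorem of Mestre and Oesterl\'e \cite{MO} on discriminants of semistable elliptic curves.

The proof of Theorem \ref{A} uses two supersingular loci, both uniformized by the definite quaternionic unitary group $J$ ramified at $l$. The first lies in the Siegel threefold in characteristic $l$. A Lefschetz theorem along it reduces Theorem \ref{A} to the same statement for $J$ with infinite level at $l$. We study the forms on $J$ by patching. Since all weights are needed, we know nothing about the singularities of the deformation rings at $l$. We therefore prove freeness only relative to the deformation ring at $p$ (Theorem \ref{free}).

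The second supersingular locus lies in the quaternionic Siegel threefold of discriminant $pl$, in characteristic $p$. It gives Ihara's lemma away from one value of $T_p$, and a factorization of the monodromy operator. Combined with self-duality, these show that freeness can fail only in high codimension. A depth argument along the unramified locus then removes the remaining points, which include the scalar Frobenius. No auxiliary level raising prime is needed.

\subsection{Survey of level lowering results}
The following are the closest results known to us, and the sources of the ideas that we borrow.
\begin{itemize}
\item In cohomological weight, besides \cite{vH,Wa1}, there is the potential level lowering of Sorensen \cite{So}. Gee and Geraghty \cite{GG} lower the level of ordinary forms by automorphy lifting.
\item In weight $2$, the lifting theorems of \cite{CG,BCGP21,BCGP25} concern ordinary representations. For level lowering modulo prime powers on $\GL_2$, see \cite{CP}.
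\item The supersingular locus in characteristic $p$ was described by Wang \cite{Wa2} and Oki \cite{Ok}. Its intersection theory and vanishing cycles are used for arithmetic level raising in \cite{Wa3,Sw}. Our Proposition \ref{ihara} is a variant of Wang's computation of the supersingular matrix.
\item Restriction to the supersingular locus in characteristic $l$ goes back to Serre \cite{Se} and Ghitza \cite{Gh}.
\item Freeness by patching is due to Diamond \cite{Di}. Manning \cite{Ma} determines patched modules from self-duality and generic rank one, and Manning and Shotton \cite{MS} prove Ihara's lemma for Shimura curves by patching. Self-duality is used for level raising in \cite{BG}.
\end{itemize}
Like \cite{Wa1}, we rely on the classification of automorphic representations of $\GSp_4$ and its inner forms.

\subsection{Notations and conventions}
Frobenius elements are geometric, and $\epsilon$ is the cyclotomic character. We may enlarge $E$ at will. For non-neat $K$, forms of level $K$ are the $K$-invariant forms of a smaller neat level. We twist the Hecke action on Siegel forms by a power of the absolute value of the similitude, so that the centre acts trivially.

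Let $S$ be a finite set of primes containing $p$, $l$, the primes of the level, and an odd prime $v_0\neq p,l$ with $v_0\not\equiv1\bmod l$. Put $\Sigma=S\smallsetminus\{p,l\}$. The algebra $\TT$ is the spherical Hecke algebra over $\cO$ away from $S$. The central operators are $1$ modulo $\fm$. Let $T_v$ and $T_{v,1}$ be the double cosets of $\mathrm{diag}(v,v,1,1)$ and $\mathrm{diag}(v^2,v,v,1)$. Our Galois representations have multiplier $\epsilon^{-3}$, and $\Frob_v$ has characteristic polynomial
\begin{equation}\label{hecke}
X^4-T_vX^3+v(T_{v,1}+v^2+1)X^2-v^3T_vX+v^6 .
\end{equation}
The universal deformation ring $R^{\mathrm{univ}}$ of $\bar\rho$, with this multiplier and unramified outside $S$, is topologically generated by traces \cite[\S7.1]{GG}.

From now on $\fm$ is large, $p\neq l$ is odd, and a sign $\eta$ is fixed. We put $\theta=\theta_\eta$ and
\[c=-\eta p .\]
If $\bar\rho$ is ramified at $p$, then $\ram_p$ is the unit ideal and there are no forms of level $\Hs(p)$ at $\fm$. So in \S\S\ref{patch}--\ref{freeness} we assume that $\bar\rho$ is unramified at $p$.

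\section{Automorphic and Galois representations}
\subsection{Large maximal ideals}
\begin{lemma}\label{large}
\begin{enumerate}
\item The image of $G_{\QQ(\zeta_{l^\infty})}$ contains $\Sp_4(k')$, and $\zeta_l$ does not lie in the field cut out by $\mathrm{ad}\,\bar\rho$.
\item There are infinitely many primes $w\not\equiv1\bmod l$ such that $\bar\rho(\Frob_w)$ is scalar.
\item If a characteristic zero lift of $\bar\rho$ has distinct Hodge--Tate weights, then the Zariski closure of its image contains $\Sp_4$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Sp_4(k')$ is perfect, and the abelianization of the projective image has order at most $2$. This gives (1). For (2), choose $\sigma$ with $\epsilon(\sigma)\equiv2$. Multiply $\sigma^2$ by an element of the commutator subgroup to make its image scalar, and apply Chebotarev's theorem.

For (3), the identity component of the closure acts without multiplicities, by Sen's theorem. The lift is not induced, because $\Sp_4(\FF_l)$ has no proper subgroup of index at most $4$. So the identity component acts irreducibly, and its derived group is $\Sp_4$ or $\mathrm{Sym}^3\SL_2$. The second case is impossible: if $t$ generates $\FF_l^\times$, then $t,1,1,t^{-1}$ do not form a geometric progression in any order.
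\end{proof}

\subsection{Two inner forms of $\GSp_4$}
Let $J$ be the quaternionic unitary similitude group of degree $2$ which is compact modulo centre at $\infty$ and non-split exactly at $l$ and $\infty$. Let $G_B=\GU_2(B)$, where $B$ is the indefinite quaternion algebra of discriminant $pl$. We identify the two groups at all finite places other than $p$. At a non-split prime $v$, let $\Pa'(v)$ be the special maximal compact subgroup which becomes paramodular after unramified base change \cite[\S3.3]{Wa1}.

Say that a pure parameter at $v$ is \emph{of type} IIa \emph{with sign} $\varepsilon=\pm1$ if its semisimplification is unramified, its monodromy operator has rank one, and Frobenius acts on the image of that operator by $\varepsilon v$. The following facts are in \cite[Appendix A]{RS} and \cite{GTk,GTn,DPRT}.
\begin{itemize}
\item A tempered packet of $\mathrm{PGSp}_4(\QQ_p)$ has a $\Pa(p)$-fixed vector only if it is unramified or of type IIa, and it is then a singleton. In the first case each eigenspace of $u$ on the fixed vectors is a line. In the second case the fixed space is a line on which $u=-\varepsilon$, and there is no $\Hs(p)$-fixed vector.
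\item A tempered packet of the non-split form has a $\Pa'(v)$-fixed vector if and only if it is of type IIa. It is then a singleton and the fixed space is a line. The Atkin--Lehner involution acts on this line by $\varepsilon$, up to a universal sign.
\end{itemize}

We also quote the following theorem. For the Galois representations see \cite[\S2.7]{BCGP21}. For the multiplicities see \cite[\S\S10--11]{RW}, and also \cite{Is}. The irreducibility of $\bar\rho$ excludes the CAP and endoscopic cases.

\begin{theorem}\label{JL}
Let $V_E$ be an irreducible algebraic representation of the adjoint group. Let $x:\TT\to\overline E$ lift $\fm$ and occur in a discrete automorphic representation of $J$ or $G_B$ which has trivial central character and is cohomological for $V_E$.
\begin{enumerate}
\item There is a representation $\rho_x:G_\QQ\to\GSp_4(\overline E)$ satisfying \eqref{hecke}. It is de Rham with distinct Hodge--Tate weights determined by $V_E$, and it is pure at all finite places.
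\item For either group, the $x$-part of the discrete spectrum is the sum, with multiplicity one, of all tensor products of members of the local packets attached to $\rho_x$ and $V_E$. The packet at $\infty$ consists of discrete series.
\end{enumerate}
\end{theorem}

\subsection{Algebraic modular forms}\label{amf}
Until \S\ref{main} we use levels $K^{pl}=\prod K_v$ such that $K_{v_0}$ is a proper principal congruence subgroup and $\ZZ_v^\times\subset K_v$ for $v\neq v_0$. These levels are neat. Let $K_l\subset J(\QQ_l)$ be compact open and contain $\ZZ_l^\times$, and put $K^p=K^{pl}K_l$. The centre acts on all the spaces below through a group of order prime to $l$, so it acts trivially after localization at $\fm$.

For a continuous $\cO[K_l/\ZZ_l^\times]$-module $W$, let $\cA(K,W)$ be the module of functions $f:J(\QQ)\backslash J(\AA^\infty)\to W$ with $f(xg)=g_l^{-1}f(x)$ for $g\in K$. It is exact in $W$. Put
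\[M_0(W)=\cA(K^p\Hs(p),W)_\fm,\qquad M_1(W)=\cA(K^p\Pa(p),W)_\fm^{u=\eta}.\]
We have $\theta:M_0\to M_1$, and the trace map $\tau:M_1\to M_0$ from level $\Pa(p)\cap\Hs(p)$. Summation over the double cosets pairs $M_i(W)$ perfectly with $M_i(W^\vee)$. The algebra $\TT$ is self-adjoint, and $\theta$ is adjoint to $2\tau$.

Let $V$ be a $K_l$-stable lattice in an algebraic representation of $J^{\mathrm{ad}}$. By Theorem \ref{JL}, $R^{\mathrm{univ}}$ acts on $M_i(V)$ through the Hecke algebra. Polynomials are dense in the continuous functions, so
\begin{equation}\label{mahler}
C^\infty(K_l/\ZZ_l^\times,E/\cO)\ \text{is an increasing union of modules}\ V\otimes E/\cO .
\end{equation}
Hence $R^{\mathrm{univ}}$ also acts on $M_i(W)$ for every smooth torsion module $W$.

Fix a Frobenius lift and a generator $t$ of tame inertia at $p$. For a lift $\rho$ of $\bar\rho$, write
\[\Phi=\rho(\Frob_p),\qquad N=\rho(t)-1,\qquad b=p^{-3}\det(\Phi-c).\]

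\begin{lemma}\label{b}
We have $\tau\theta=b$ on $M_0(V)$, and $\theta\tau=b$ on $M_1(V)$.
\end{lemma}
\begin{proof}
Counting vertices in the building gives
\[\tau\theta=p^3+p^2+p+1+T_{p,1}+\eta(p+1)T_p,\]
which equals $b$ by \eqref{hecke}. The second identity can be checked on eigenspaces in characteristic zero. In type IIa with $u=\eta$, both sides vanish. In the unramified case $b\neq0$ by purity, so $\theta$ is bijective and the second identity follows from the first.
\end{proof}

\subsection{Cohomology of the quaternionic Siegel threefold}
Let $X_B$ be the Shimura variety of $G_B$ of level $K^p\Pa'(p)$.

\begin{proposition}\label{coh}
\begin{enumerate}
\item If $W$ is finitely generated over $\cO$, then $\rH^i_c(X_{B,\overline\QQ},W)_\fm=\rH^i(X_{B,\overline\QQ},W)_\fm$, and this group vanishes for $i\neq3$.
\item The algebra $\TT$ acts semisimply on $\rH^3(X_{B,\overline\QQ},V)_\fm\otimes\overline E$, and the $x$-eigenspace is a direct sum of copies of $\rho_x$.
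\end{enumerate}
\end{proposition}
\begin{proof}
(1) By d\'evissage and Hochschild--Serre, it suffices to treat $W=k$ for all $K_l$. The boundary cohomology is induced from the Levi subgroup $B^\times\times\mathbb G_m$. So for each of its eigensystems there is a character $\chi$ of $G_\QQ$ such that $\chi(\Frob_v)$ is a root of \eqref{hecke} for almost all $v$. This cannot hold for $\fm$, because $\bar\rho$ takes the value $-1$ on the commutator subgroup. Hence $\rH^i_c=\rH^i$ at $\fm$.

Yang and Zhu \cite{YZ} prove the following for Shimura varieties of abelian type, when $l$ exceeds the Coxeter number. After localization at a generic parameter at an odd unramified prime, mod $l$ cohomology vanishes below the middle degree, and compactly supported cohomology vanishes above it. A parameter at a split prime $w$ is generic if no root takes the value $w$ on it. Lemma \ref{large}(2) supplies such a prime.

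(2) By (1) the cohomology is interior, so $\TT$ acts semisimply. Let $U_x$ be the $x$-eigenspace, and let $\Gamma$ be the Zariski closure of $G_\QQ$ in $\GL(\rho_x)\times\GL(U_x)$. By the congruence relation \cite{We} and Chebotarev's theorem, for every $(g,g')\in\Gamma$ the characteristic polynomial of $g$ kills $g'$. Thus the kernel $\Gamma_0$ of the first projection is unipotent, and the weights of a maximal torus on $U_x$ are among those on $\rho_x$.

The weights on $\mathrm{Lie}\,\Gamma_0$ therefore lie in the root lattice of $\Sp_4$. If $\Gamma_0\neq1$, Lemma \ref{large}(3) shows that zero is one of them. Then some $\gamma_0\neq1$ in $\Gamma_0$ commutes with the torus. Its product with a regular element of the torus is not semisimple on $U_x$, although it is killed by a separable polynomial. So $\Gamma_0=1$, and $\Gamma$ is generated by $\Sp_4$ and scalars. The standard representation is minuscule, so $U_x$ is a sum of copies of it.
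\end{proof}

Let $H(V)$ be the Atkin--Lehner eigenspace of $\rH^3(X_{B,\overline\QQ},V)_\fm$ on which the sign at $p$ is $\varepsilon=-\eta$. It is free over $\cO$ and killed by $b$. Since $\bar\rho$ is absolutely irreducible, the group algebra $R^{\mathrm{univ}}[G_\QQ]$ acts on it through its quotient $\mathrm{Mat}_4(R^{\mathrm{univ}})$. Poincar\'e duality pairs $H(V)$ perfectly with $H(V^\vee)$.

\section{The quaternionic Siegel threefold in characteristic $p$}
\subsection{The supersingular locus}
The PEL model of $X_B$ over $\ZZ_p$ is regular. Its geometric special fibre $\overline X$ is smooth except at finitely many ordinary double points. By \cite[Corollary 4.6]{LS}, its nearby cycles compute the cohomology of the generic fibre, with and without supports.

The supersingular locus is uniformized by $J$ and a Rapoport--Zink space with an action of $J(\QQ_p)=\GSp_4(\QQ_p)$. Its reduced scheme has the following description \cite{Wa2,Ok}; see also \cite[\S7]{Wa1}.
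\begin{itemize}
\item The singular points of the special fibre are indexed by $\GSp_4(\QQ_p)/\Pa(p)$.
\item The irreducible components form two orbits, which we call the first and second kind. Each orbit is indexed by $\GSp_4(\QQ_p)/\Hs(p)$.
\item Each component is the smooth surface $\langle z,z^{(p)}\rangle=0$ in the projective space of a symplectic $\FF_p^4$. Its $\FF_p$-points are the singular points of $\overline X$ on it. Its $\FF_p$-rational isotropic lines are its intersections with the components of the other kind that are adjacent in the building. Components of the same kind meet only at singular points.
\item A singular point lies on $p+1$ components of each kind, and each of the first kind is adjacent to each of the second. The two sets are permuted by the two factors of the quotient $\SL_2(\FF_p)^2$ of $\Pa(p)\cap\Sp_4(\QQ_p)$.
\end{itemize}

\begin{lemma}\label{rulings}
At a singular point, the tangent planes of the two kinds of components lie in opposite rulings of the tangent cone. Adjacent components meet with multiplicity one.
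\end{lemma}
\begin{proof}
Let $Z_i$ and $Z'_j$, for $0\leq i,j\leq p$, be the components through the point, and let $\ell_{ij}$ be the line common to $Z_i$ and $Z'_j$. When one index is fixed, these are distinct lines in a $\PP^3$, so they have distinct tangents.

Suppose that some $Z_i$ and $Z'_j$ have the same tangent plane. By transitivity, all the components then have one tangent plane $\Pi$. Choose a group element that fixes $Z_0$ and every $Z'_j$, and moves $Z_1$. It fixes the $p+1\geq 3$ tangents of the $\ell_{0j}$, so it acts trivially on $\PP(\Pi)$. But it moves the tangent of $\ell_{10}$, a contradiction.

So the tangent planes of $Z_i$ and $Z'_j$ meet in exactly a line, and lie in opposite rulings. The scheme $Z_i\cap Z'_j$ contains a curve and has a one-dimensional tangent space at the point, so it is smooth there.
\end{proof}

\subsection{Ihara's lemma away from one eigenvalue}
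\begin{proposition}\label{ihara}
There is an integer $\nu$, depending only on $p$, such that $T_p-\eta\nu$ kills the cokernel of $\tau:M_1(V)\to M_0(V)$, for all $K^p$ and $V$.
\end{proposition}
\begin{proof}
The cokernel is dual to the kernel of $\theta$ on $M_0(V^\vee\otimes E/\cO)$. After shrinking $K_l$, it suffices to treat $f\in M_0(\Lambda)$ with trivial coefficients and $\theta f=0$.

Let $D$ be the divisor on $\overline X$ with coefficients $f$ on the components of the first kind and $-\eta f$ on those of the second kind. It has a class $[D]\in\rH^2(X^\circ,\Lambda)_\fm$, where $X^\circ$ is the smooth locus; we ignore Tate twists. Consider the exact sequence
\[\rH^2(\overline X,\Lambda)\to\rH^2(X^\circ,\Lambda)\to\bigoplus_{x\ \mathrm{singular}}\rH^3_x(\overline X,\Lambda).\]
At a double point, $\rH^3_x=\Lambda$ is the local class group tensored with $\Lambda$. A smooth surface through $x$ has class $1$ or $-1$ according to its ruling. By Lemma \ref{rulings}, the image of $[D]$ on the right is therefore $\theta f=0$.

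The vanishing cycles are concentrated in degree $3$. So $\rH^2(\overline X,\Lambda)_\fm=\rH^2(X_{B,\overline\QQ},\Lambda)_\fm$, which is zero by Proposition \ref{coh}. Hence $[D]=0$.

Let $Z$ be a component of the first kind, and take a smooth hyperplane section of $Z$ which avoids the singular points. Let $\nu$ be the degree of the normal bundle of $Z$ on this curve. By homogeneity it depends only on $p$. Each adjacent component meets the curve once, by Lemma \ref{rulings}, and no other component meets it. So the degree of $[D]$ on the curve is $(\nu f-\eta T_pf)(Z)$. This must vanish for every $Z$.
\end{proof}

The value of $\nu$ will play no role.

\subsection{The Picard--Lefschetz formula}
\begin{proposition}\label{PL}
There are maps $\gamma:H(V)\to M_1(V)$ and $\delta:M_1(V)\to H(V)$ which are functorial in $V$ and commute with all Hecke operators away from $pl$. Up to a fixed unit, $\delta$ for $V$ is adjoint to $\gamma$ for $V^\vee$. Moreover
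\begin{equation}\label{PLeq}
\delta\gamma=N,\qquad \gamma\circ(\Phi-pc)=0,\qquad \gamma\alpha\delta=\tr(\alpha N)\quad\text{for }\alpha\in\mathrm{Mat}_4(R^{\mathrm{univ}}).
\end{equation}
\end{proposition}
\begin{proof}
At a double point, the vanishing cycles with coefficients $\cO$ form a free module of rank one. An ordering of the two rulings determines a generator. Lemma \ref{rulings} gives an equivariant ordering. So the sum of the vanishing cycles with coefficients $V$ is $\cA(K^p\Pa(p),V)$. Let $\gamma$ be the canonical map to it. The model is regular, so the Picard--Lefschetz formula \cite[XV]{SGA7} says that $t-1=\delta\gamma$, where $\delta$ is a unit multiple of the adjoint of $\gamma$.

All the modules are torsion free, so the remaining claims can be checked on the eigenspace of a system $x$. The maps respect the chosen signs, because $x$ determines $\varepsilon$. If $\rho_x$ is unramified at $p$, then $H_x=0$ and $N=0$, and there is nothing to prove.

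Otherwise $\rho_x$ is of type IIa. The discrete series packet contributes four dimensions to $\rH^3$. So Theorem \ref{JL} and Proposition \ref{coh} give $H_x\cong\rho_x^{\oplus m}$ with $m=\dim M_{1,x}$. The operator $N$ has rank $m$ on $H_x$. Hence $\gamma$ is surjective and $\ker\gamma=\ker N$. The last two identities now follow from $N\Phi=pcN$ and $N\alpha N=\tr(\alpha N)N$.
\end{proof}

\section{Deformation rings and patching}\label{patch}
\subsection{The local ring at $p$}
Let $\cG$ be the $\cO$-scheme of elements $\Phi\in\GSp_4$ with multiplier $p^3$. It is smooth of relative dimension $10$. Put
\[Y=\{(\Phi,v)\in\cG\times\AA^4:\ (\Phi-c)v=0\}.\]
The symplectic form identifies the cokernel of the transpose of $\Phi-c$ with $L=\mathrm{coker}(\Phi-pc)$. Thus $\cO(Y)=\bigoplus_m\mathrm{Sym}^mL$. Let $R_p$ be the completion of the even part of this ring at $(\bar\rho(\Frob_p),0)$.

The pair $\Phi$ and $N=\langle\,\cdot\,,v\rangle v$ defines a tamely ramified lift of $\bar\rho|_{G_{\QQ_p}}$ over $R_p$. This makes $R_p$ a quotient of the universal lifting ring. Every unramified lift, and every lift of type IIa with sign $-\eta$, factors through it.

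Let $C_0$ be a power series ring over $\cO$. Put $R=C_0\widehat\otimes_\cO R_p$, let $I$ be the ideal generated by the entries of $N$, and put $A=R/I$. The ring $A$ is a completion of $C_0\otimes\cO(\cG)$, so it is regular. For $z\in\Spec A$, put
\[h(z)=\dim A_z,\qquad j(z)=\dim\ker(\Phi(z)-c).\]

\begin{lemma}\label{ring}
\begin{enumerate}
\item $R$ is the even part of a $\ZZ/2$-graded local complete intersection $\widetilde R$. It is reduced and Gorenstein of dimension $\dim A$, and it is regular outside $V(I)$. We have $\Ann(I)=bR$ and $\Ann(b)=I$.
\item For all $m\geq0$, the $A_z$-module $(I^m/I^{m+1})_z$ has depth at least $h(z)-j(z)$.
\item If $j(z)=1$, then $I_z$ is generated by one element $a$, and $A_z/b$ and $R_z/b$ are regular.
\item In a fibre of $\cG$, the elements with a given characteristic polynomial and with $\dim\ker(\Phi-c)=j\geq1$ form a set of codimension at least $2j$. In characteristic zero, the whole locus $j\geq2$ has codimension $4$.
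\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Sp_4$ acts transitively on nonzero vectors, with smooth stabilizers of dimension $6$. So both $\{v\neq0\}$ and $\{v=0\}$ in $Y$ are smooth of relative dimension $10$. The four equations of $Y$ therefore form a regular sequence. The scheme $Y$ is generically smooth, and hence reduced.

The involution $v\mapsto-v$ is free on $\{v\ne0\}$. It fixes a generator of the dualizing sheaf, since there are four odd variables and four odd equations. So the even part is Gorenstein. The transition formula for the regular sequences $v$ and $(\Phi-c)v$ shows that the annihilator of $v$ is $(b)$. These properties pass to $R$ by excellence, which proves (1).

We have $I^m/I^{m+1}=A\otimes\mathrm{Sym}^{2m}L$. Near $z$, the matrix $\Phi-c$ is equivalent to the sum of an identity matrix and a matrix of size $j(z)$. So the graded pieces of the Koszul complex give free resolutions of length at most $j(z)$. This proves (2).

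If $j(z)=1$, then $L$ is locally cyclic with annihilator $(b)$, and the even part of $\cO(Y)$ is locally $\cO(\cG)[a]/(ab)$. The adjugate of $\Phi(z)-c$ has rank one. So the derivative of $b$ along $\xi\in\mathfrak{sp}_4$ has the form $\langle\xi v_1,v_2\rangle$ with $v_1,v_2\neq0$. This is not identically zero, which proves (3).

For (4), there are finitely many conjugacy classes with a given characteristic polynomial, and their centralizers have dimension at least $2$. Let $j\geq2$. If $p\neq1$ in the field, then $\Phi$ is semisimple with eigenvalues $c,c,pc,pc$, and its centralizer is $\GL_2$. If $p=1$ in the field, then $c^{-1}\Phi\in\Sp_4$. For $j=2$, it is the identity on a symplectic plane or is unipotent of type $(2,2)$. For $j=3$ it is a transvection, and for $j=4$ it is the identity. The centralizers have dimension at least $4$, $6$ and $10$ respectively.
\end{proof}

\subsection{The patched modules}
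Take $K_l=\Pa'(l)$, and let $V$ be a lattice in an irreducible algebraic representation. Then $V^\vee$ is a lattice in an isomorphic representation. A prime on a module or a map denotes the same object for $V^\vee$. Let $\cH$ be the Hecke algebra over $\cO$ of $\prod_{v\in\Sigma}K_v$, with the anti-involution $*$ given by inversion.

\begin{proposition}\label{patching}
There are a reduced, equidimensional, complete local flat $\cO$-algebra $C$, a power series ring $S_\infty$ over $\cO$ with augmentation ideal $\mathfrak a$, and a local map $S_\infty\to R_\infty=C\widehat\otimes_\cO R_p$, such that $\dim S_\infty=\dim R_\infty$. There are $R_\infty\otimes\cH$-modules $M_0,M_1,H$ and $M_0',M_1',H'$ with the following properties.
\begin{enumerate}
\item They are finite free over $S_\infty$. Modulo $\mathfrak a$ they become $M_0(V),M_1(V),H(V)$ and the corresponding modules for $V^\vee$. The ring $R_\infty$ surjects onto the Hecke algebra of these reductions, and the entries of $N$ generate the image of $\ram_p$.
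\item The entries of $N$ kill $M_0$, and $b$ kills $H$. We have $H=R_\infty^4\otimes M_2$ for a module $M_2$.
\item There are $R_\infty\otimes\cH$-linear maps $\theta,\tau,\gamma,\delta$ which lift the given ones and satisfy Lemma \ref{b} and \eqref{PLeq}. The element $\tr\,\Phi-\eta\nu$ kills the cokernel of $\tau$. The primed modules satisfy (2) and (3) as well.
\item For $M=M_0,M_1,H$ there are $R_\infty$-linear isomorphisms $M'\cong\Hom_{S_\infty}(M,S_\infty)$. Under them $\theta$ is adjoint to $2\tau'$, $\delta$ to a unit multiple of $\gamma'$, and $h\in\cH$ to $h^*$. There are also isomorphisms $M[1/l]\cong M'[1/l]$ commuting with all the operators.
\item $C\otimes\cH[1/l]$ acts on the modules $M[1/l]$ through a finite $C[1/l]$-algebra.
\end{enumerate}
\end{proposition}
\begin{proof}
This is the Taylor--Wiles--Kisin construction for $\GSp_4$, as in \cite[\S7]{GG} and \cite[\S\S2.4, 7]{BCGP21}. We recall the setup and verify the additional points.

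For $v\in\Sigma$, let $R_v$ be the reduced flat quotient of the lifting ring. Let $R_l$ be the semistable lifting ring with the Hodge type of $V$. These are equidimensional, of relative dimension $10$ and $14$ respectively \cite{BeG}. By Lemma \ref{large}(1), $\bar\rho$ is vast in the sense of \cite[\S7.5]{BCGP21}. So for some $q$ and every $m$ there is a set $Q_m$ of $q$ primes $w\equiv1\bmod l^m$, at which $\bar\rho(\Frob_w)$ has distinct eigenvalues, which kills the dual Selmer group. The $S$-framed global ring is then generated over the local rings by $g=2q+|S|-5$ elements. Put
\[C=\bigl(R_l\,\widehat\otimes\,\widehat{\textstyle\bigotimes}_{v\in\Sigma}R_v\bigr)[[x_1,\dots,x_g]].\]
Let $S_\infty$ have $2q$ diamond variables and $11|S|-1$ framing variables. Both $S_\infty$ and $R_\infty$ have dimension $11|S|+2q$.

At $w\in Q_m$, use the subgroup of the Iwahori group whose quotient $\Delta_w$ is the maximal $l$-quotient of the finite torus modulo the centre. Localize at one ordering of the residual Frobenius eigenvalues, by means of the operators $U_s$ for $s$ in the positive cone of the torus. The resulting modules are free over $\cO[\prod\Delta_w]$, and their coinvariants are the original modules. For $H$ this uses Proposition \ref{coh}(1). By Theorem \ref{JL}, the diamond operators act through inertia, and the local lifting rings act through $R_v$, $R_l$ and $R_p$. We patch along an ultrafilter \cite[\S4]{Ma}. This is a functor, so all the maps and identities persist. This gives (1)--(3).

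For (4), let $w_0$ be the longest Weyl element. Modulo the centre, $w_0sw_0^{-1}=s^{-1}$. For $s$ in the positive cone the lengths add in the resulting braid relation. So the invertible operator $T_{w_0}$ at $w$ conjugates $U_s$ and the diamond operators to their transposes. After composing the natural pairings with the operators $T_{w_0}^{\pm1}$, all these operators are self-adjoint. The pairings are then perfect on the chosen localizations. They give perfect pairings with values in $\cO[\prod\Delta_w]$, which patch. An inclusion $V\subset V^\vee$ has cokernel killed by a fixed power of $l$, and gives the last assertion of (4).

For (5), $\cH[1/l]$ is finite over its centre, which is finitely generated \cite{Be}. On a Bernstein component, the Frobenius eigenvalues of the parameter are constants times the weights of the torus of unramified twists \cite{GTk}. So the map from the component to characteristic polynomials is finite. Each generator of the centre therefore satisfies a monic equation whose coefficients are polynomials in the entries of the $\rho(\Frob_v)$, for $v\in\Sigma$. These equations do not depend on $Q_m$, so they persist after clearing denominators.
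\end{proof}

Choose a power series subring $C_0\subset C$ over which $C$ is finite, and form $R$, $I$ and $A$ as above. All the patched modules are maximal Cohen--Macaulay over $R$, and we allow this term to include zero. In particular $M_0$ is free over $A$, say of rank $r$.

For these modules, $\Hom_{S_\infty}(M,S_\infty)$ and $\Hom_R(M,R)$ are both Matlis dual to the top local cohomology of $M$. So we may take the pairings in (4) to be perfect $R$-valued pairings $\langle\ ,\ \rangle$, with the same adjunctions.

\section{Ribet's principle for the definite group}\label{freeness}
\begin{theorem}\label{free}
$M_1$ is free over $R$, and $\tau$ induces an isomorphism $M_1/IM_1\cong M_0$.
\end{theorem}

Call $z\in\Spec R$ \emph{good} if both assertions hold at $z$, for $V$ and for $V^\vee$. This is an open condition. Outside $V(I)$ the ring is regular, so these points are good. Outside $V(b)$ we have $R=A$ and $\tau$ is bijective, so these points are good too.

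For $z\in V(I,b)$ we write $h=h(z)$ and $j=j(z)\geq1$, and we let $U$ be the punctured spectrum of $R_z$. If $h\geq2$ and $U$ is good, then freeness at $z$ already implies that $z$ is good. Indeed, a map of free $A_z$-modules which is bijective in codimension one is bijective.

\subsection{The generic fibre over $C_0$}
\begin{proposition}\label{generic}
Every point of $\Spec R$ over the generic point of $C_0$ is good. The modules $M_1$ and $M'_1$ have rank $r$ on every irreducible component of $\Spec R$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to rank at most one.} Tensor everything with a finite extension $F$ of the fraction field of $C_0$. By Proposition \ref{patching}(5), $C\otimes\cH$ then acts through a finite-dimensional $F$-algebra, and we choose $F$ to split it. It suffices to treat the summands $eM_0$, $eM_1$ and $eH$, for a primitive idempotent $e$ of this algebra.

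Irreducible smooth representations of $\mathrm{PGSp}_4(\QQ_v)$ are self-dual \cite{RS}. So $e$ and $e^*$ belong to the same simple module, and they are conjugate. Composing the pairings with a conjugating element makes the three summands self-dual and preserves the adjunctions.

We claim that $eM_0$ and $eM_1$ have generic rank at most one on each component. This rank is the multiplicity of a simple $\cH$-module in a geometric generic fibre of $M_i$ over $R_\infty$. Each component of the support is finite and surjective over $\Spec S_\infty$, so it contains a point $x$ over $\mathfrak a$. The fibre at $x$ is an eigenspace of $M_i(V)\otimes\overline E$. It is multiplicity free over $\cH$, by Theorem \ref{JL} and because the relevant local spaces at $p$ and $l$ are lines. Choose a valuation ring of the geometric generic point which dominates $x$. The image of $M_i$ generates a lattice whose reduction is a quotient of the fibre at $x$. By Brauer--Nesbitt, a repeated factor in the generic fibre would give a repeated factor at $x$. This proves the claim.

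We now omit $e$ from the notation and use induction on $h$.

\emph{Step 2: $h=1$.} By Lemma \ref{ring}, $j=1$, and the completion of $R_z$ is a node $F'[[a,b]]/(ab)$ over a field $F'$. We work over this ring. A nonzero torsion-free module of rank at most one on each branch is isomorphic to $R$, $R/a$, $R/b$ or $R/a\oplus R/b$.

Suppose that $M_1$ has a summand $R/a$, with generator $m$. Then $M_0\cong R/a$, say with generator $s$, and $\theta s=ym$ for some $y\in R/a$. The summands $R/a$ and $R/b$ are orthogonal. So $\langle m,m\rangle$ and $\langle s,s\rangle$ both generate $bR\cong R/a$. But
\[y^2\langle m,m\rangle=\langle\theta s,\theta s\rangle=2\langle s,\tau\theta s\rangle=2b\langle s,s\rangle .\]
This is impossible, since $b$ is a uniformizer of $R/a$.

Suppose that $M_1\cong R/b$. By \eqref{PLeq}, $M_2$ has rank one, so $H\cong(R/b)^4$. The entries of $N=\delta\gamma$ generate the maximal ideal $(a)$ of $R/b$. On the other hand, $\delta$ is adjoint to $\gamma$ up to a unit. So these entries generate the square of the ideal generated by the entries of $\gamma$. This is again impossible.

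So either $M_1=0$, and then $M_0=0$, or $M_1\cong R$ and $M_0\cong R/a$. In the second case $\theta(M_0)\subset bM_1$, so $\tau\theta=b$ forces $\tau$ to be surjective. Thus $z$ is good.

\emph{Step 3: $h\geq2$.} By induction $U$ is good, and it is connected because $R_z$ has depth at least $2$. We may assume that $M_1|_U$ is a line bundle $\mathcal L$. Its square is trivial by self-duality. Since $M_{1,z}=\Gamma(U,\mathcal L)$, it suffices to show that $\mathcal L$ is trivial.

If $h\leq3$, then $j=1$ by Lemma \ref{ring}(4). So $R_z$ is the fibre product of the regular local rings $A_z$ and $R_z/b$ over the regular local ring $A_z/b$. The bundle is trivial on each branch. Hence $\mathrm{Pic}\,U$ is the group of units on the punctured spectrum of $A_z/b$, modulo $(A_z/b)^\times$. This is $\ZZ$ for $h=2$ and zero for $h=3$. It has no torsion, so $\mathcal L$ is trivial.

If $h\geq4$, the complete intersection $\widetilde R_z$ is parafactorial \cite[XI, 3.13]{SGA2}. So the sections of the pullback of $\mathcal L$ form a graded free $\widetilde R_z$-module of rank one. It has a homogeneous generator. Odd sections vanish on the non-empty set $U\cap V(I)$, so the generator is even, and it trivializes $\mathcal L$.

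This proves the first assertion. For the second, $\Spec R$ is connected in codimension one and regular outside $V(I)$. So every component contains a generic point of $V(I,b)$. Such a point lies over the generic point of $C_0$, because $A/b$ is flat over $C_0$. Hence $M_1$ and $M_1'$ are free of rank $r$ there.
\end{proof}

\subsection{Three criteria}
Let $z\in V(I,b)$.

\begin{lemma}\label{crit1}
If $\tau$ and $\tau'$ are surjective at $z$, then $z$ is good.
\end{lemma}
\begin{proof}
The pairing on $M_0\times M_0'$ takes values in $\Ann(I)=bR$. So it equals $b\,(\ ,\ )$ for a perfect $A$-valued pairing $(\ ,\ )$. For $m\in M_1$ and $m'\in M'_1$ we have
\[b\langle m,m'\rangle=\langle\theta\tau m,m'\rangle=2b\,(\tau m,\tau'm').\]
Hence $\langle m,m'\rangle\equiv2(\tau m,\tau'm')\bmod I$. Lifts of dual bases of $M_{0,z}$ and $M'_{0,z}$ therefore have an invertible Gram matrix. They span free direct summands of rank $r$. The complements are torsion free, and they have rank zero by Proposition \ref{generic}. So they vanish.
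\end{proof}

\begin{lemma}\label{crit2}
If $U$ is good, $j=1$ and $h\geq3$, then $z$ is good.
\end{lemma}
\begin{proof}
Localize at $z$. By \eqref{PLeq}, $\gamma$ factors through $L\otimes M_2\cong M_2$. The resulting map $M_2\to M_1$ is injective, because $\delta\gamma=N$ and $M_2$ is torsion free over $R/b$. Its image is killed by $b$, so it lies in $\ker\tau$. The image also contains $IM_1$, because $\gamma\alpha\delta=\tr(\alpha N)$. On $U$ we have $\ker\tau=IM_1$. So
\[0\to M_2\to M_1\xrightarrow{\ \tau\ }M_0\to0\]
is an exact sequence of sheaves on $U$.

All three modules have depth at least $3$. They equal their sections on $U$, and $\rH^1(U,M_2)=0$. Hence $\tau$ is surjective at $z$. The same holds for $\tau'$, and Lemma \ref{crit1} applies.
\end{proof}

\begin{lemma}\label{crit3}
If $U$ is good and $h-j\geq3$, then $z$ is good.
\end{lemma}
\begin{proof}
Replace $R$ by its completion at $z$. By Lemma \ref{ring}(2), every $I^m/I^{m+1}$ has depth at least $3$. So
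\[\Gamma(U,R/I^m)=R/I^m,\qquad\rH^1(U,I^m/I^{m+1})=0 .\]
On $U$ the module $M_1$ is locally free and $M_1/IM_1\cong A^r$. Hence $I^mM_1/I^{m+1}M_1\cong(I^m/I^{m+1})^r$ on $U$. A basis therefore lifts successively through all the powers of $I$. This trivializes $M_1$, and so also $M_1^*=\Hom_R(M_1,R)$, on the formal completion of $U$ along $V(I)$.

The ring of functions on this formal scheme is $\varprojlim R/I^m=R$. So the coordinates in the two trivializations are linear maps
\[\varphi_1,\dots,\varphi_r:M_1\to R,\qquad \psi_1,\dots,\psi_r:M_1^*\to R .\]
The module $M_1$ is reflexive, so $\psi_i\in M_1$. On the formal scheme, the $\psi_i$ are the chosen basis and the $\varphi_i$ are its dual basis. Therefore the matrix $(\varphi_i(\psi_{i'}))$ is the identity over $R$. Thus $M_1$ has a free direct summand of rank $r$, and it is free by Proposition \ref{generic}. The same argument applies to $M_1'$.
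\end{proof}

\subsection{Proof of Ribet's principle}
\begin{proof}[Proof of Theorem \ref{free}]
Suppose that some point is not good, and let $z$ be a generic point of the closed set of such points. Then $z\in V(I,b)$ and $U$ is good. By Proposition \ref{generic}, $z$ lies over a prime of $C_0$ of height at least one.

By Lemma \ref{crit1} and Proposition \ref{patching}(3), we have $\tr\,\Phi(z)=\eta\nu$. Together with $b(z)=0$ and the multiplier $p^3$, this determines the characteristic polynomial of $\Phi(z)$. The ring $A$ is flat over $C_0\otimes\cO(\cG)$, so Lemma \ref{ring}(4) gives
\[h\geq 2j+1 .\]
If $j=1$, then $z$ is good by Lemma \ref{crit2}. If $j\geq2$, then $h-j\geq3$, and $z$ is good by Lemma \ref{crit3}. This is a contradiction.
\end{proof}

\begin{corollary}\label{definite}
For every $K^p$ and every $\Lambda$-module $W$ with trivial action, $\theta$ is a bijection from $M_0(W)$ onto $M_1(W)[\ram_p]$.
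\end{corollary}
\begin{proof}
Call a coefficient module \emph{admissible} if this conclusion holds for it. First take $K_l=\Pa'(l)$. Reducing Theorem \ref{free} modulo $\mathfrak a$ gives $M_1(V)/\ram_p\cong M_0(V)$. By Pontryagin duality, $V^\vee\otimes E/\cO$ is admissible whenever $V\otimes E$ is irreducible.

The functors $M_i$ are exact, so a diagram chase shows that extensions of admissible modules are admissible. By \eqref{mahler}, $C^\infty(K_l/\ZZ_l^\times,E/\cO)$ is therefore admissible. This is the assertion for $E/\cO$-valued forms of infinite level at $l$. Taking invariants under any $K_l$, and then $\varpi^i$-torsion, gives it for $W=\cO/\varpi^i$. Every $\Lambda$-module is a direct sum of such modules.
\end{proof}

\section{Main level lowering theorem}\label{main}
\subsection{A Lefschetz theorem for the supersingular locus}
Let $K$ be a neat level prime to $l$. Let $X$ be the Siegel threefold of level $K$ over $W(\overline\FF_l)/l^i$. Let $\widehat X$ be its completion along the supersingular locus, which is a proper curve.

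\begin{lemma}\label{lef}
For every vector bundle $\cV$ on $X$, the map $\rH^0(X,\cV)\to\rH^0(\widehat X,\cV)$ is bijective.
\end{lemma}
\begin{proof}
The bundle $\det\omega$ is ample on the minimal compactification $X^*$. Modulo $l$, the supersingular locus in $X^*$ is the zero set of the second Hasse invariant on the zero set of the first \cite{Bo}. By ampleness, suitable powers of the two invariants extend to sections $s_0,s_1$ of one power of $\det\omega$. After taking further powers, we can choose $s_2,s_3$ such that the four sections have no common zero, and lift all four modulo $l^i$.

We obtain a finite map $\pi:X^*\to\PP^3$. The preimage of the line $\ell=\{s_0=s_1=0\}$ is, as a set, the supersingular locus. The image of the boundary has dimension at most one and does not meet $\ell$. Let $\Omega$ be its complement. Since $X$ is smooth, $\pi$ is flat over $\Omega$, and $\mathcal F=\pi_*\cV|_\Omega$ is a vector bundle. The complement of $\pi^{-1}\Omega$ in $X$ has codimension at least two. So $\rH^0(X,\cV)=\rH^0(\Omega,\mathcal F)$, while $\rH^0(\widehat X,\cV)$ is the module of formal sections of $\mathcal F$ along $\ell$.

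Dualizing a presentation of $\mathcal F^\vee$ gives an exact sequence
\[0\to\mathcal F\to\bigoplus\cO_{\PP^3}(a_\alpha)\to\bigoplus\cO_{\PP^3}(b_\beta)\]
on $\Omega$. Both functors are left exact, so we may assume that $\mathcal F=\cO_{\PP^3}(m)$. Its formal sections along $\ell$ are
\[\prod_{\alpha,\beta\geq0}s_0^\alpha s_1^\beta\,\rH^0\bigl(\ell,\cO_\ell(m-\alpha-\beta)\bigr).\]
These are the homogeneous polynomials of degree $m$, as are the sections on $\Omega$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{A}]
We may shrink $K^{pl}$ to a level as in \S\ref{amf}. Indeed, injectivity at all such levels forces the preimage of an invariant form to be invariant. We may also extend scalars from $\ZZ_l$ to $W(\overline\FF_l)$. Let $\cV$ be the automorphic sheaf of weight $\kappa$ with coefficients in $\Lambda$. Since $\Lambda$ is a sum of cyclic $\ZZ_l$-modules, Lemma \ref{lef} identifies modular forms with formal sections of $\cV$.

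By \cite[Theorem 6.30]{RZ}, the formal completion is
\[J(\QQ)\backslash\bigl(\mathfrak X\times J(\AA^{\infty,l})/K\bigr),\]
compatibly with the Hecke operators, where $\mathfrak X$ is the supersingular Rapoport--Zink space at $l$. Put $\Pi=\rH^0(\mathfrak X,\cV)$. By the product formula, our normalizing twist of the Hecke action amounts to twisting the action of $J(\QQ_l)$ on $\Pi$ by a smooth character. We make this twist.

A formal section is a $J(\QQ)$-equivariant function $f:J(\AA^{\infty,l})/K\to\Pi$. Setting $\tilde f(x)=x_l^{-1}f(x^l)$ identifies such sections with the functions
\begin{equation}\label{equiv}
\tilde f:J(\QQ)\backslash J(\AA^\infty)/K\to\Pi,\qquad g\tilde f(xg)=\tilde f(x)\quad\text{for all }g\in J(\QQ_l).
\end{equation}

Write $\Pi=\varprojlim\Pi_\alpha$, where $\Pi_\alpha$ runs over the modules of sections on the closed subschemes of $\mathfrak X$ of finite type. By the rigidity of quasi-isogenies, an open subgroup of $J(\QQ_l)$ acts trivially on such a subscheme and on the restriction of $\cV$ to it. So each projection $\tilde f_\alpha$ is an algebraic modular form of finite level, with values in the trivial module $\Pi_\alpha$.

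If $f$ is killed by a power of $\fm$, then so is $\tilde f_\alpha$. The form $\tilde f_\alpha$ is invariant under $\QQ^\times$ and under the centre away from $l$. By density it is invariant under the whole centre. So it lies in one of the spaces of \S\ref{amf}. The finite module $\cM_\kappa(K,\Lambda)_\fm$ embeds in one such space, or in the sum of two of them with opposite signs. Its Hecke algebra is therefore a quotient of $R^{\mathrm{univ}}$, as asserted in the introduction.

Corollary \ref{definite} now shows that $\theta$ is injective and that $\ram_p$ kills its image. Conversely, let $f$ have level $K^{pl}\Pa(p)$, with $uf=\eta f$ and $\ram_pf=0$. By the same corollary, $\tilde f_\alpha=\theta F_\alpha$ for a unique form $F_\alpha$ of level $K^{pl}\Hs(p)$ killed by a power of $\fm$. By uniqueness the $F_\alpha$ are compatible. They define a function $F$ with values in $\Pi$ and $\theta F=\tilde f$.

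For $g\in J(\QQ_l)$, the function $x\mapsto gF(xg)$ has the same properties as $F$. So it equals $F$, again by uniqueness. Thus $F$ satisfies \eqref{equiv}, and it is a formal section. By Lemma \ref{lef} it comes from $\cM_\kappa(K^{pl}\Hs(p),\Lambda)$. By injectivity, every power of $\fm$ that kills $f$ also kills $F$. Summing over the two signs $\eta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By induction we may assume that $P=p$. The hypothesis says that $\ram_pf=0$. So $f=\theta_+g_++\theta_-g_-$ for unique $g_\pm$. By uniqueness, the $g_\pm$ have the same eigenvalues as $f$. At least one of them is not killed by $\varpi^{n-1}$.
\end{proof}

\subsection{Abelian surfaces}
\begin{proof}[Proof of Theorem \ref{C}]
In our normalization the representation of $f_\sA$ is $\rH^1(\sA_{\overline\QQ},\ZZ_l)(-1)$. So its maximal ideal is large. If $p\,\|\,N$, then $\sA$ is semistable at $p$ with toric rank one. By Grothendieck's description of the component group through the monodromy pairing \cite[IX]{SGA7}, $\sA[l^n]$ is unramified at $p$ if and only if $l^n\mid c_p$. Since $f_\sA$ is primitive, this holds if and only if $\ram_p$ kills $f_\sA\bmod l^n$. So (1) follows from Theorem \ref{A}.

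In case (2), Theorem \ref{B} gives a nonzero eigenform in $\cM_{(2,2)}(\Pa(M),\FF_l)$ with the eigenvalues of $f_\sA$. Fix a neat normal subgroup of $\Pa(M)$ and a toroidal compactification at that level. Exclude the primes which divide this level, the index of the subgroup, or the order of the torsion in $\rH^1$ of $(\det\omega)^2$ on the compactification. For all other $l$, Koecher's principle shows that every mod $l$ form of weight $2$ and level $\Pa(M)$ lifts to characteristic zero. The Deligne--Serre lemma then lifts the eigenvalues. The resulting eigenform is cuspidal and is not a Gritsenko lift, because $\bar\rho$ is irreducible.

For (3), suppose that $l$ divides all the $c_p$. Theorem \ref{B} then gives a nonzero Siegel modular form over $\FF_l$ of weight $2$ and level one. But for $l\geq5$ the ring of such forms is generated in weights $4$, $6$, $10$, $12$ and $35$ \cite{Ic}. This is a contradiction.
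\end{proof}

\end{document}
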